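# Symplectic interiors do not determine their boundaries.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eliashberg and Hofer asked when the interior of a compact symplectic manifold determines its boundary, and proposed the ball as a test case. We show that a generic domain with an elliptic closed characteristic, for instance a generic convex domain near the ball, lies in a smooth family of domains with symplectomorphic interiors and pairwise non-symplectomorphic boundaries. The ball itself does not determine its boundary in any dimension $2n\ge4$, even among star-shaped sets with smooth boundary. In dimensions four and six, the boundary of a symplectic ball is round exactly when it has contact type.

## Introduction

A *domain* will be a compact codimension zero submanifold $X$, with non-empty smooth boundary, of a symplectic manifold $(M,\omega)$ of dimension $2n\ge 4$. The kernel of $\omega|_{\partial X}$ integrates to the characteristic foliation. Eliashberg and Hofer [EH] asked under which conditions $(\partial X,\omega|_{\partial X})$ is determined by the symplectic manifold $\operatorname{int}X$. They gave examples where it is not, and singled out the ball as a test case.

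Much of the boundary dynamics is now known to be visible from the inside. This holds for the action spectrum of a non-degenerate Liouville domain [CFHW, Hu]. By Opshtein's theorem [Op], it holds for the whole foliation when the symplectomorphism of the interiors extends to a homeomorphism of the closures. One could therefore hope that the counterexamples are exceptional. Our main result says that they are typical.

Two hypersurfaces are *symplectomorphic* if some diffeomorphism between them matches the restrictions of $\omega$. They are *$C^r$-equivalent* if some $C^r$-diffeomorphism (a homeomorphism for $r=0$) matches their characteristics. A closed characteristic is *elliptic* if the eigenvalues of its linearized return map have modulus one, and *strongly elliptic* if they are moreover simple. The domains with a strongly elliptic closed characteristic form a $C^2$-open set $\mathcal E$. *Generic* refers to a residual set in the $C^\infty$ topology.

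**Theorem 1.** *Let $X$ be a generic domain in $\mathcal E$. Every neighbourhood of $X$ contains a smooth family of domains $(X_t)_{t\in[0,1]}$, with $X_0=X$, such that:*

1. *the interiors of the $X_t$ are all symplectomorphic;*
2. *for $t\ne t'$, the hypersurfaces $\partial X_t$ and $\partial X_{t'}$ are not $C^1$-equivalent, hence not symplectomorphic.*

*Moreover $X_t=\Phi_t(X)$, where $\Phi_t$ is a symplectic homeomorphism of $M$ which is smooth outside one closed characteristic of $\partial X$.*

The $X_t$ share all their symplectic capacities, and every other invariant of the interior. The last assertion also shows that the rigidity theorem of [Op] is optimal: symplectic homeomorphisms preserve characteristic foliations up to homeomorphism, but generically not up to $C^1$-diffeomorphism.

The next statement locates the set $\mathcal E$. In dimension four it identifies, generically, the condition under which the interior prevents the boundary from being deformed.

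**Theorem 2.** (a) *The round ball in $\mathbb R^{2n}$ has a $C^2$-neighbourhood in which a generic domain satisfies the conclusion of theorem 1, with all $X_t$ strictly convex.*

(b) *Fix a four-dimensional Liouville domain with connected boundary, and consider the domains of its completion bounded by graphs over this boundary. They contain a $C^2$-open and $C^2$-dense set in which a generic domain $X$ satisfies exactly one of the following.*

- *The Reeb flow is Anosov, and every smooth deformation $X_t$ of $X$ with exact symplectomorphic interiors has $\partial X_t$ symplectomorphic to $\partial X$ for small $t$.*
- *The conclusion of theorem 1 holds, with exact symplectomorphisms between the interiors.*

*For star-shaped domains in $\mathbb R^4$, only the second case occurs.*

We then turn to the test case. Put $B(a)=\{\pi|z|^2<a\}\subset\mathbb C^n$. Two positive results were known, both in dimension four. The boundary is round if the symplectomorphism with $B(1)$ extends to a homeomorphism of the closures [Op], or if the domain is Liouville (see the survey [CG]). Neither hypothesis can be dropped.

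**Theorem 3.** (a) *For every $n\ge2$ there is a domain in $\mathbb R^{2n}$ whose interior is symplectomorphic to $B(1)$ and whose boundary has a non-closed characteristic. Each ray from the origin meets this boundary once, and transversally except along two $(n-1)$-tori.*

(b) *For every domain $X$ and every $p\in\partial X$, there is a continuum of domains which coincide with $X$ outside a given neighbourhood of $p$, have interiors symplectomorphic to $\operatorname{int}X$, and have pairwise non-$C^0$-equivalent boundaries.*

**Theorem 4.** *Let $X$ be a domain with $\operatorname{int}X$ symplectomorphic to $B(1)$ and $\partial X$ of contact type. Then the characteristics are closed, of action $1$, and are the fibres of a circle bundle. Its base is a symplectic manifold $(Q,\sigma)$, homotopy equivalent to $\mathbb{CP}^{n-1}$, with $c_1(Q)=n[\sigma]$. If $2n\le6$, then $\partial X$ is symplectomorphic to the round sphere $\partial B(1)$.*

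Two points are left open. Theorem 1 says nothing about domains outside the closure of $\mathcal E$. For $2n\ge8$, we do not know whether $Q$ is the standard projective space.

Several ideas below come from earlier work. Theorem 1 uses limits of conjugations, as in Anosov–Katok [AK]. The Anosov half of theorem 2 is the classical argument of [GK, LMM]. Theorem 3 uses a Hamiltonian version of Wilson's mirror plug [Wi], close to Kerman's [Ke]. The idea of altering closed characteristics by plugs which leave the interior unchanged is due to Cieliebak [Ci]; the case of the ball is recorded as open in [Op]. Spectral criteria for periodicity related to theorem 4 appear in [GGM].

In section 1 we introduce symplectic shears and reduce theorem 1 to their generic existence, which is established in section 2. Section 3 proves theorem 2, and section 4 deals with the ball.

Our sign convention is that $\omega=dp\wedge dq$ gives $\dot q=\partial_pH$. Angles belong to $\mathbb R/\mathbb Z$.

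## 1. Symplectic shears.

The space of domains is second countable and locally modelled on Fréchet spaces, so theorem 1 is a local statement. Fix $X_*\in\mathcal E$, a strongly elliptic closed characteristic of $S_*=\partial X_*$, a collar $S_*\times(-1,1)$, and a Riemannian distance $d$ on $M$. Let $\mathcal N$ be a small neighbourhood of $X_*$. Each $X\in\mathcal N$ is bounded by a graph over $S_*$, and the chosen orbit continues to a strongly elliptic closed characteristic $\gamma_X\subset\partial X$.

For three compact sets, put
$$D(A_1,A_2,A_3)=\min\{\operatorname{diam}\{x_1,x_2,x_3\}: x_i\in A_i\}.$$
An $L$-Lipschitz map multiplies $D$ by at most $L$.

**Definition 1.1.** A *$k$-shear* for $X\in\mathcal N$ consists of a compactly supported Hamiltonian $K$, with flow $\phi_K^s$, and of three distinct non-degenerate closed characteristics $\gamma_1,\gamma_2,\gamma_3$ of $\partial X$, such that:

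1. $\operatorname{supp}K\cup\gamma_1\cup\gamma_2\cup\gamma_3\subset\{0<d(\cdot,\gamma_X)<1/k\}$;
2. $d(x,\phi_K^s(x))<1/k$ for all $x\in M$ and $s\in[0,1]$;
3. $\phi_K^s(\partial X)$ is the graph of a function $f_s$ on $S_*$, and $(s,q)\mapsto f_s(q)-f_0(q)$ has $C^k$-norm less than $1/k$ on $[0,1]\times S_*$;
4. $D(\gamma_1,\gamma_2,\gamma_3)>k\,D(\phi_K^1\gamma_1,\phi_K^1\gamma_2,\phi_K^1\gamma_3)$.

Thus a shear hardly moves the hypersurface, but it brings three closed characteristics much closer to each other.

**Proposition 1.2.** *For every $k$, the domains which admit a $k$-shear form an open and dense subset of $\mathcal N$.*

To exploit condition 4, we must be able to recognize individual closed characteristics. The *trace* of a closed characteristic is the trace of its linearized return map. A symplectic matrix and its inverse have the same trace, so traces are preserved by $C^1$-equivalences.

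**Lemma 1.3.** (i) *Let $\gamma\subset\partial X$ be a closed characteristic with linearized return map $A$. Every symplectic matrix $A'$ near $A$ is the linearized return map of the same curve $\gamma$ for a domain $X'$ which differs from $X$ only near one point of $\gamma$. Moreover $X'\to X$ as $A'\to A$.*

(ii) *For a generic domain, distinct closed characteristics have distinct traces.*

*Proof.* (i) Choose Darboux coordinates $(z,x,y)\in\mathbb C^{n-1}\times\mathbb R^2$ in which $X=\{y\le0\}$ and $\gamma=\{z=0,\,y=0\}$. Replace $X$ by $\{y\le\beta(x)\chi(z)q(z)\}$. Here $q$ is a small quadratic form, and $\beta,\chi$ are cut-off functions with $\int\beta=1$ and $\chi=1$ near $0$. This composes $A$ with the time-one map of $-q$. These time-one maps fill a neighbourhood of the identity.

(ii) For $L\in\mathbb N$, consider the following property: the closed characteristics and multiple covers of length at most $L$ are non-degenerate, and the simple ones among them have distinct traces. It is open, by compactness and the implicit function theorem.

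By Robinson's theorem [Ro], on a generic hypersurface all closed characteristics and their covers are non-degenerate. Only finitely many then have length at most $L$, and (i) separates their traces. So the property is also dense. Intersect over $L$. ∎

*Proof of theorem 1 (assuming proposition 1.2).* A generic $X\in\mathcal N$ satisfies lemma 1.3 (ii) and admits $k$-shears for all $k$. Fix such an $X$, bounded by the graph of $f_0$.

Let $(a_j,b_j)_{j\ge1}$ be a sequence containing infinitely often every pair of rationals $0<a<b<1$. Let $\beta_j:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,a_j]$ and to $1$ on $[b_j,1]$. Fix $r\in\mathbb N$ and $\varepsilon>0$.

We choose inductively $k_j$-shears $(K_j,\gamma_1^j,\gamma_2^j,\gamma_3^j)$, with graph functions $f^j_s$. By conditions 1 and 3, taking $k_j\to\infty$ fast enough ensures that:

- the compact sets $\operatorname{supp}K_j\cup\gamma^j_1\cup\gamma^j_2\cup\gamma^j_3$ are pairwise disjoint;
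- $(t,q)\mapsto f^j_{\beta_j(t)}(q)-f_0(q)$ has $C^{r+j}$-norm less than $2^{-j}\varepsilon$.

Define $\Phi_t=\phi_{K_j}^{\beta_j(t)}$ on $\operatorname{supp}K_j$, and $\Phi_t=\mathrm{Id}$ elsewhere. By condition 2, $\Phi_t$ and its inverse are the uniform limits of the finite partial compositions and of their inverses. So $\Phi_t$ is a symplectic homeomorphism.

The supports accumulate only on $\gamma_X$. Hence on $M\setminus\gamma_X$, the map $\Phi_t$ is the time-one map of the smooth Hamiltonian $\sum_j\beta_j(t)K_j$. Since $\gamma_X\subset\partial X$, it restricts to a symplectomorphism from $\operatorname{int}X$ onto the interior of $X_t:=\Phi_t(X)$. This symplectomorphism is exact when $\omega$ is.

As the supports are disjoint, $\partial X_t$ is the graph of
$$f_0+\sum_j\big(f^j_{\beta_j(t)}-f_0\big).$$
The series converges in $C^\infty([0,1]\times S_*)$, and its sum has $C^r$-norm less than $\varepsilon$. So $(X_t)$ is a smooth family of domains, as close to $X$ as we wish.

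Each term of the series vanishes near the projection of $\gamma_X$, so $\partial X_t$ is tangent to $\partial X$ to infinite order along $\gamma_X$. It follows that $\gamma\mapsto\Phi_t(\gamma)$ is a trace-preserving bijection between the closed characteristics of $\partial X$ and those of $\partial X_t$.

Suppose now that $t<t'$ and that $g:\partial X_t\to\partial X_{t'}$ is a $C^1$-equivalence. Since traces distinguish closed characteristics, $g(\Phi_t\gamma)=\Phi_{t'}\gamma$ for every $\gamma$. Infinitely many $j$ satisfy $t<a_j<b_j<t'$, and for those
$$g(\gamma_i^j)=\phi^1_{K_j}(\gamma_i^j),\qquad i=1,2,3.$$
By condition 4, the Lipschitz constant of $g^{-1}$ exceeds $k_j$ for all these $j$. This is absurd. ∎

## 2. Proof of proposition 1.2.

Openness is clear. Non-degenerate closed characteristics persist, and the four conditions are open for a fixed $K$.

For density, we first make the hypersurface integrable near $\gamma_X$. It then has many exact symmetries, which rotate its invariant tori independently. We use one of them to align three closed characteristics, and we make these characteristics non-degenerate at the very end.

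**Lemma 2.1.** *The following domains $X$ are dense in $\mathcal N$. Near $\gamma_X$ there are symplectic coordinates $(\theta_0,I_0,z)\in T^*S^1\times\mathbb C^{n-1}$ in which $\gamma_X=\{I_0=0,\,z=0\}$ and*
$$\partial X=\{I_0+P(I)=0\},\qquad I=(\pi|z_1|^2,\dots,\pi|z_{n-1}|^2),$$
*where $P$ is a polynomial whose Hessian at $0$ is invertible.*

*Proof.* The isotropic neighbourhood theorem provides coordinates with $\gamma_X=\{I_0=0,\,z=0\}$. Along $\gamma_X$ we have $T\partial X=(T\gamma_X)^\omega=\ker dI_0$. So $\partial X=\{I_0+H(\theta_0,z)=0\}$ with $H=O(|z|^2)$, and the characteristics are the trajectories of the time-periodic Hamiltonian $H$. Time-periodic canonical changes of $z$ lift to symplectic changes of $(\theta_0,I_0,z)$.

By strong ellipticity and Floquet's theorem, we may assume that $H=\sum\alpha_jI_j+O(|z|^3)$. After a small perturbation, $1,\alpha_1,\dots,\alpha_{n-1}$ are rationally independent. For any $r$, the Birkhoff normal form then gives coordinates in which $H=P(I)+O(|z|^{r+1})$ with $P$ a polynomial.

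Let $\chi$ be a cut-off function equal to $1$ near $0$. The function $H-\chi(z/\delta)(H-P)$ equals $P$ near $z=0$, and tends to $H$ in $C^r$ as $\delta\to0$. As $r$ is arbitrary, this gives an approximation in the $C^\infty$ topology. Adding a small multiple of $|I|^2$, suitably cut off, makes the Hessian invertible. ∎

Take $X$ as in the lemma, and let $\theta_j$ be the angle of $z_j$. On the torus of $\partial X$ with actions $I$, the characteristics are given by
$$\dot\theta_0=1,\qquad(\dot\theta_1,\dots,\dot\theta_{n-1})=\nabla P(I).$$
Choose a small $I^*$ with positive entries such that:

- its torus lies in the integrable region, within distance $1/k$ of $\gamma_X$;
- $\nabla P$ is a local diffeomorphism at $I^*$;
- $\nabla P(I^*)=p/q$, with $p\in\mathbb Z^{n-1}$ and $q\in\mathbb N$.

From now on we work in a fixed compact neighbourhood of this torus, where the action-angle coordinates are bi-Lipschitz. The constants $c,C>0$ do not depend on the large integer $N$ introduced next.

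Let $T_N\subset\partial X$ be the torus with actions $I^N$ near $I^*$ defined by
$$\nabla P(I^N)=\frac pq+\frac1{Nq}(1,0,\dots,0).$$
All its characteristics are closed, and $0<|I^{N\pm1}-I^N|\le C/N^2$. The homomorphism
$$\ell_N(\theta)=Nq\,\theta_1-(Np_1+1)\,\theta_0\ \in\mathbb R/\mathbb Z$$
is constant along these characteristics. It is affine in $N$, so
$$\ell_{N-1}+\ell_{N+1}=2\ell_N.\tag{1}$$

Let $\gamma_1\subset T_{N-1}$ and $\gamma_2\subset T_N$ be the characteristics through the points with all angles zero. Put $s_N=1/(2(N+1)q)$. Let $\gamma_3\subset T_{N+1}$ be the characteristic through the point with $\theta_1=s_N$ and all other angles zero. Thus $\ell_{N-1}=0$ on $\gamma_1$, $\ell_N=0$ on $\gamma_2$, and $\ell_{N+1}=1/2$ on $\gamma_3$.

If $\theta^i$ denotes the angles of any point of $\gamma_i$, then (1) gives
$$\ell_{N-1}(\theta^1-\theta^2)+\ell_{N+1}(\theta^3-\theta^2)=\tfrac12.$$
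Since $\ell_{N\pm1}$ are $CN$-Lipschitz, we get
$$D(\gamma_1,\gamma_2,\gamma_3)\ge c/N.\tag{2}$$

Write $A=(I_0,I)$, and let $A^{N+1}$ be its value on $T_{N+1}$. Put
$$K=-s_N\,(I_1-I_1^{N+1})\;\chi\!\left(\frac{A-A^{N+1}}{\delta}\right),$$
where $\chi$ is a fixed cut-off function equal to $1$ near $0$. We take $\delta$ so small that $\operatorname{supp}K$ lies in our neighbourhood and misses $T_{N-1}\cup T_N$.

The flow of $K$ preserves the actions, hence $\partial X$. So condition 3 holds, with $f_s=f_0$. We have $|\partial K/\partial A|\le Cs_N$ independently of $\delta$, which gives condition 2 for large $N$. Condition 1 holds by construction.

Finally, $\phi_K^1$ fixes $\gamma_1$ and $\gamma_2$, and translates $T_{N+1}$ by $-s_N$ in the direction $\theta_1$. The three image curves therefore all pass through points with zero angles, and
$$D(\phi^1_K\gamma_1,\phi^1_K\gamma_2,\phi^1_K\gamma_3)\le C/N^2.$$
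Together with (2), this gives condition 4 for large $N$.

Now fix $N$ and $K$. By lemma 1.3 (i), an arbitrarily small perturbation of $X$ makes the three curves $\gamma_i$ non-degenerate closed characteristics. Conditions 1–4 are open, so the perturbed domain has a $k$-shear. ∎

## 3. Proof of theorem 2.

**Lemma 3.1.** *A domain with an elliptic closed characteristic lies in the $C^\infty$-closure of $\mathcal E$.*

*Proof.* By lemma 1.3 (i), it suffices to approximate a symplectic matrix $A$ with spectrum on the unit circle by symplectic matrices with simple spectrum on the unit circle.

Write the Jordan decomposition $A=A_s\exp(e)$. Here $A_s$ generates a relatively compact group, and $e$ is a nilpotent element of the Lie algebra of its centralizer, which is reductive. If $e\neq0$, the Jacobson–Morozov theorem completes it to an $\mathfrak{sl}_2$-triple $(e,h,f)$ in this Lie algebra. If $e=0$, put $f=0$.

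For $\varepsilon>0$, the element $e-\varepsilon f$ generates a compact group which commutes with $A_s$. So $A_s\exp(e-\varepsilon f)$ is symplectically conjugate to a diagonal unitary matrix. We perturb the diagonal entries of the latter. ∎

*Proof of (a).* Ekeland [Ek] proved that a convex hypersurface carries an elliptic closed characteristic if its $2$-homogeneous Hamiltonian satisfies $a\,\mathrm{Id}\le H''\le b\,\mathrm{Id}$ with $0<a\le b<2a$. This condition defines a $C^2$-neighbourhood of the ball, consisting of strictly convex domains. By lemma 3.1, $\mathcal E$ is open and dense in it, and theorem 1 applies. ∎

*Proof of (b).* By Newhouse's theorem ([Ne], see also [BFR]), the connected closed hypersurfaces of a symplectic four-manifold which are Anosov or have a strongly elliptic closed characteristic form a $C^2$-open and $C^2$-dense set. The two cases exclude each other. The first one does not occur on $S^3$, which carries no Anosov flow. In the second case we apply theorem 1.

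It remains to treat a deformation $X_t$ of an Anosov domain. For small $t$ it gives a smooth family of contact forms $\alpha_t$ on a fixed manifold, whose Reeb fields $R_t$ are Anosov, hence transitive and non-degenerate.

Non-degenerate Liouville domains with exact symplectomorphic interiors have the same action spectrum [CFHW, Hu], and this set is countable. So the action of each closed orbit stays constant as we continue it in $t$. This means that $\int_\gamma\dot\alpha_t=0$ for every closed orbit $\gamma$ of $R_t$.

The smooth Livšic theorem with parameters [LMM] now provides a smooth family of functions $u_t$ with $\dot\alpha_t(R_t)=du_t(R_t)$. Define $W_t\in\ker\alpha_t$ by $\iota_{W_t}d\alpha_t=du_t-\dot\alpha_t$. The flow of $W_t$ pulls $d\alpha_t$ back to $d\alpha_0$. ∎

## 4. The ball from the inside.

### 4.1. Invisible modifications of the boundary.

A *box* for $X$ is an open set $W=E\times(-\eta,\eta)^2\subset M$, with coordinates $(z,x,y)$, in which
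$$\omega=\omega_E+dy\wedge dx,\qquad X\cap W=\{y\le0\}.$$
We also require a proper submersion $\mu$ from $E$ onto a neighbourhood $\mathcal O$ of $0$ in $\mathbb R^m$, whose components Poisson commute. Their joint flow is denoted by $\varphi^\tau$, $\tau\in\mathbb R^m$, and we write $u=\mu(z)$.

**Lemma 4.1.** *Let $g(u,x)$ be a continuous compactly supported function on $\mathcal O\times(-\eta,\eta)$, odd in $x$, with $|g|\le\eta/32$. There is a symplectomorphism from $\{y<0\}$ onto $\{y<g(u,x)\}$ which is the identity outside a compact subset of $W$.*

*Proof.* Choose smooth functions $g_j$, odd in $x$, with $g_0=0$ and $|g_j-g|\le2^{-j-5}\eta$. We take them supported in a fixed compact set $L=L_0\times[-\eta',\eta']$, with $\eta'<\eta$.

Interpolate from $g_j$ to $g_{j+1}$ as $y$ runs through $[-2^{-j-1}\eta,-2^{-j-2}\eta]$. This produces a smooth function $\tilde g(u,x,y)$ on $\{y<0\}$, odd in $x$ and supported over $L$, such that
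$$\tilde g=0\ \text{ for }y\le-\eta/2,\qquad|\partial_y\tilde g|\le\tfrac12,\qquad\tilde g\to g\ \text{ uniformly as }y\to0.$$
By oddness, $G(u,x,y)=\int_{-\eta}^x\tilde g(u,s,y)\,ds$ is also supported over $L$. Define $\Psi(z,x,y)=(z',x',y')$ by
$$x=x'+\partial_yG,\qquad y'=y+\partial_xG,\qquad z'=\varphi^{-\partial_uG}(z),$$
where all derivatives of $G$ are evaluated at $(u,x',y)$.

Fix $u$. Since $1+\partial_y\tilde g\ge1/2$, the map $(x',y)\mapsto(x,y)$ is a diffeomorphism of $(-\eta,\eta)\times(-\eta,0)$. For the same reason, $(x',y)\mapsto(x',y')$ is a diffeomorphism from this rectangle onto $\{-\eta<y'<g(u,x')\}$. As $\varphi^\tau$ preserves the fibres of $\mu$, the map $\Psi$ is a diffeomorphism between the two required sets. It is the identity unless $(u,x)\in L$ and $y\ge-\eta/2$.

Differentiating the identity $dG=\partial_uG\cdot du+(y'-y)\,dx'+(x-x')\,dy$ gives
$$dy'\wedge dx'=dy\wedge dx+\sum_i du_i\wedge d(\partial_{u_i}G).$$
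On the other hand, $z'$ pulls $\omega_E$ back to $\omega_E-\sum_i du_i\wedge d(\partial_{u_i}G)$. So $\Psi$ is symplectic. ∎

### 4.2. Proof of theorem 3.

The point is that a continuous function can have a smooth graph without being smooth, and that such a graph can trap characteristics.

Let $C\subset(0,\eta)$ be compact and non-empty, and let $\kappa_0\ge0$ be a smooth function vanishing exactly on $C$. Put $\kappa(u,x)=\kappa_0(x)+u_2^2+\dots+u_m^2$. Let $w(u,x)$ be the unique real root of
$$w^3+\kappa w=u_1.$$
This function is continuous, smooth outside $\{0\}\times C$, and satisfies $|w|\le|u_1|^{1/3}$.

Choose cut-off functions $\chi_0$ and $\chi_1$ with values in $[0,1]$. The first is supported in the unit ball and equals $1$ near $0$. The second is supported in $(0,\eta)$ and equals $1$ near $C$. Set
$$g_+(u,x)=\chi_0(u/\delta)\,\chi_1(x)\,w(u,x),\qquad g(u,x)=g_+(u,x)-g_+(u,-x).$$
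Let $X_C$ be obtained from $X$ by replacing $\{y\le0\}$ with $\{y\le g\}$ in $W$. For small $\delta$, lemma 4.1 shows that $\operatorname{int}X_C$ is symplectomorphic to $\operatorname{int}X$.

Put $\Sigma_\pm=\{u=0,\ \pm x\in C,\ y=0\}$. Near $\Sigma_\pm$ we have $X_C=\{F\le0\}$, where
$$F=y^3+\kappa(u,\pm x)\,y\mp u_1,$$
and $dF=\mp d\mu_1\neq0$ along $\Sigma_\pm$. Elsewhere $F=y-g$ is a smooth defining function. Hence $X_C$ is a domain with smooth boundary. Inside $W$, its characteristics have the following properties.

- The function $u$ is constant along each of them.
- The sets $\Sigma_\pm$ are unions of characteristics, namely orbits of $\mu_1$.
- Along every other characteristic, $x$ is strictly monotone, because $\partial_yF>0$.

In particular, a characteristic through a point with $u=0$ and $x=0$ stays forever in $W$ between $\Sigma_-$ and $\Sigma_+$. It is not closed.

*Proof of (a).* Let $(I_j,\theta_j)$ be the usual action-angle coordinates of $\mathbb C^n$, and let $X=\{\sum I_j\le1\}$. Write
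$$I=\tfrac{1+y}{n}(1,\dots,1)+J,\qquad\theta=\vartheta+x\,(1,\dots,1),\qquad\textstyle\sum J_j=0,\quad\sum\vartheta_j=0.$$
For small $J$ and $|x|,|y|<\eta<1/2n$, these are coordinates, in which $\omega=\sum dJ_j\wedge d\vartheta_j+dy\wedge dx$. They define a box, with $\mu=(J_1,\dots,J_{n-1})$. Take for $C$ a single point. Then $\Sigma_\pm$ are two $(n-1)$-tori, $\operatorname{int}X_C$ is a symplectic ball, and $\partial X_C$ has a non-closed characteristic.

The radial Liouville field is $Z=(1+y)\partial_y+u\cdot\partial_u$. Where $w$ is smooth,
$$|u\cdot\partial_uw|=|w|\,\frac{|w^2+\kappa-2(u_2^2+\dots+u_m^2)|}{3w^2+\kappa}\le3|w|.$$
So $u\cdot\partial_ug=O(\delta^{1/3})$, and for small $\delta$ we have $Z(y-g)>0$ wherever $g$ is smooth. On the rays with $u=0$, we simply have $y-g=y$. Thus each ray meets $\partial X_C$ once, and transversally outside $\Sigma_\pm$. ∎

*Proof of (b).* Choose Darboux coordinates near $p$ in which $X=\{y\le0\}$. Let $E$ be a neighbourhood of a small product torus in $\mathbb C^{n-1}$, and let $\mu$ consist of the action variables, normalized to vanish on this torus. Then $\Sigma_+\cong T^{n-1}\times C$ is a union of closed characteristics.

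For an open subset $V$ of a hypersurface, denote by $\operatorname{Per}(V)$ the union of the closed characteristics contained in $V$. On a given hypersurface, only countably many compact sets are of this form. Indeed, if $\operatorname{Per}(V)$ is compact, it equals $\operatorname{Per}(V')$ for any finite union $V'$ of elements of a countable base with $\operatorname{Per}(V)\subset V'\subset V$. The homeomorphism types of these compact sets therefore form a countable collection, which is invariant under $C^0$-equivalence.

For $\partial X_C$, the open set $V=\partial X_C\cap W\cap\{x>0\}$ gives $\operatorname{Per}(V)\cong T^{n-1}\times C$. If $C$ is totally disconnected, it is the space of components of this set. There is a continuum of homeomorphism types of totally disconnected compact subsets of an interval [Re]. Each $C^0$-equivalence class accounts for countably many of them, so the $\partial X_C$ represent a continuum of classes. ∎

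**Remark.** One may also take $m=1$, and for $E$ a collar of any closed hypersurface of $\mathbb R^{2n-2}$, rescaled to be small. Its characteristic flow then appears on $\Sigma_+$. So every such flow occurs, up to a time change, in the boundary of a symplectic $2n$-ball.

### 4.3. Proof of theorem 4.

The manifold $X$ is contractible, and its interior is simply connected at infinity. So $Y=\partial X$ is a homotopy sphere. A contact form $\alpha$ with $d\alpha=\omega|_Y$ therefore extends to a primitive of $\omega$ on $X$. By Stokes' theorem,
$$\int_Y\alpha\wedge d\alpha^{n-1}=\int_{B(1)}\omega^n=1.\tag{3}$$
In particular, $X$ is a Liouville domain.

Let $\psi^s$ be the Liouville flow on its completion. Let $\rho\ge0$ be the continuous function with $\rho\circ\psi^s=e^s\rho$ and $X=\{\rho\le1\}$. It is smooth where positive, and it generates the Reeb flow on $Y$. Put $U_a=\{\rho<a\}$ and $h(z)=\pi|z|^2$.

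**Lemma 4.2.** *For every $k\ge1$ there is a symplectomorphism $\Theta:B(2)\to U_2$ with $|\rho\circ\Theta-h|\le4/k$.*

*Proof.* Let $\Phi:B(1)\to U_1$ be a symplectomorphism. The maps $\Phi_a(z)=\psi^{\log a}\Phi(z/\sqrt a)$ are symplectomorphisms $B(a)\to U_a$, and they depend smoothly on $a$.

Put $a_j=2j/k$. We construct symplectomorphisms $\Theta_j=\chi_j\circ\Phi_{a_j}:B(a_j)\to U_{a_j}$, where $\chi_j$ is a compactly supported Hamiltonian diffeomorphism of $U_{a_j}$. We start from $\chi_1=\mathrm{Id}$.

Given $\Theta_j$, choose a closed centred ball $K_j\subset B(a_j)$ so large that
$$K_j\supset B(a_{j-1}),\qquad\Theta_j(K_j)\supset U_{a_{j-1}}.$$
For $a\in[a_j,a_{j+1}]$, the restrictions $\Phi_a|_{K_j}$ form an isotopy of symplectic balls in $U_{a_{j+1}}$. By isotopy extension, there is a compactly supported Hamiltonian diffeomorphism $\chi'$ of $U_{a_{j+1}}$ with $\chi'\circ\Phi_{a_{j+1}}=\Phi_{a_j}$ on $K_j$. Put $\chi_{j+1}=\chi_j\circ\chi'$, so that $\Theta_{j+1}=\Theta_j$ on $K_j$.

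The map $\Theta=\Theta_k$ agrees with $\Theta_j$ on $K_j$ for every $j\le k$. Hence $h<a_{j-1}$ implies $\rho\circ\Theta<a_j$, and $\rho\circ\Theta<a_{j-1}$ implies $h<a_j$. The estimate follows. ∎

*The Reeb flow is $1$-periodic.* Fix $f\in C_c^\infty((0,2))$ with $f(r)=r$ on $[1/2,3/2]$. Suppose that the time-one map of the Reeb flow is not the identity. Then the time-one map of $f\circ\rho$ displaces some embedded symplectic ball $V\subset\{3/4<\rho<5/4\}$, of capacity $c_0>0$.

Take $\Theta$ as in lemma 4.2 with $k\ge16$. Consider the compactly supported Hamiltonians $F=f\circ\rho\circ\Theta$ and $G=f\circ h$ on $\mathbb R^{2n}$. The map $\phi^1_G$ is the identity on $\{1/2\le h\le3/2\}$, and this set contains both $\Theta^{-1}(V)$ and its image under $\phi^1_F$. So $(\phi^1_G)^{-1}\circ\phi_F^1$ displaces $\Theta^{-1}(V)$.

The Hofer norm of this map is at most $\operatorname{osc}(F-G)\le8\max|f'|/k$. By Hofer's energy-capacity inequality [HZ], it is at least $c_0$. This is a contradiction for large $k$.

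*The circle action is free.* Let $v$ generate $H^2(\mathbb{CP}^\infty;\mathbb Z)$, and consider the Borel fibration $Y\to Y_{S^1}\to\mathbb{CP}^\infty$. In the Cartan model, where the differential is $d-v\,\iota_R$ with $R$ the Reeb field, we have
$$(d-v\,\iota_R)\Big(\alpha\wedge\sum_{j=0}^{n-1}v^{\,n-1-j}(d\alpha)^j\Big)=-v^n.$$
So the class of $\alpha\wedge d\alpha^{n-1}$ transgresses to $\pm v^n$. By (3), this class generates $H^{2n-1}(Y;\mathbb Z)$. Therefore $H^*_{S^1}(Y;\mathbb Z)=\mathbb Z[v]/(v^n)$.

An orbit with stabilizer of order $l$ has equivariant cohomology $\mathbb Z[v]/(lv)$, where $v^n$ vanishes only if $l=1$. So the action is free.

The quotient $Q$ is simply connected and has cohomology ring $\mathbb Z[v]/(v^n)$. It is thus homotopy equivalent to $\mathbb{CP}^{n-1}$. The form $d\alpha$ descends to a symplectic form $\sigma$ whose class generates $H^2(Q;\mathbb Z)$. Write $c_1(Q)=c\,[\sigma]$.

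*We have $c=n$.* Since $X\subset U_2\cong B(2)$, the domain $X$ embeds exactly in $\mathbb R^{2n}$, so its symplectic homology vanishes [Vi, Ri]. With $\mathbb Z/2$ coefficients, $SH^+_*(X)\cong H_{*+n-1}(X,\partial X)$ is then one-dimensional and concentrated in degree $n+1$.

The $j$-fold covers of the fibres have Robbin–Salamon index $2jc$. The Morse–Bott spectral sequence [KvK] converges to $SH^+_*(X)$, and its first page is $\bigoplus_{j\ge1}H_{*-2jc+n-1}(Y)$. It has one generator in each of the degrees
$$2jc-n+1,\qquad 2jc+n\qquad(j\ge1).$$
If $c\le0$, all these degrees are at most $n$, which is impossible. So $c>0$. The lowest generator then has degree $2c-n+1$, and all the others have degree at least $2c-n+3$. It must survive, so $2c-n+1=n+1$ and $c=n$.

*Dimensions four and six.* If $n=2$, then $Q$ is a sphere of area $1$. If $n=3$, then $Q$ is a closed symplectic four-manifold with $b_2=1$ and $c_1=3[\sigma]$. By Ohta–Ono [OO] it is diffeomorphic to $\mathbb{CP}^2$. By the theorem of Gromov and Taubes [Ta], it is symplectomorphic to the Fubini–Study plane with lines of area $1$.

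In both cases the symplectomorphism matches the Euler classes of $Y\to Q$ and of the Hopf bundle. It therefore lifts to a diffeomorphism $Y\to\partial B(1)$, which pulls the standard symplectic form back to $d\alpha$. ∎
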